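# Steady Euler flows on $\mathbb R^3$ with arbitrary measurable dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every aperiodic flow preserving an infinite $\sigma$-finite measure is isomorphic, with no change of time, to the motion of the fluid particles in a steady Euler flow on Euclidean $\mathbb R^3$. In particular, there is a steady Euler flow which is ergodic on the whole of $\mathbb R^3$, so that almost every stream line is dense in space. The solutions are Beltrami fields, with no bound imposed at infinity. Whereas the universality discovered by Berger, Florio and Peralta-Salas is approximate and concerns return maps to small disks, the one obtained here is exact and involves almost every particle. The main new tool is a global approximation theorem for Beltrami fields which creates no bounded recurrent motion other than saddle points. We combine it with a cutting and stacking construction carried out with thin vortex tubes.

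## 1. Introduction and statements of the main results

A steady Euler flow is a divergence-free vector field $X$ such that $X\times\operatorname{curl}X$ is a gradient. Arnold [Ar] showed that, in the analytic compact setting, the stream lines lie on invariant surfaces unless $X$ and $\operatorname{curl}X$ are everywhere collinear. Complicated motion should therefore be sought among the **Beltrami fields**, which we normalize by
$$\operatorname{curl}X=X .$$
Such a field is analytic and solves the Euler equations with pressure $-|X|^2/2$. We call it **entire** if it is defined on $\mathbb R^3$, and we denote its local flow by $\phi_X^t$.

Arnold expected the stream lines of Beltrami fields to be very intricate, and Hénon's computations [He] showed some that appear to fill three-dimensional regions. Two questions follow. Can a stream line fill the whole fluid? Does the Euler equation restrict the statistical behavior of the particles at all? We answer both on $\mathbb R^3$.

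**Definition 1.1.** Let $(T^t)$ be a Borel flow on a standard Borel space $\Omega$, preserving a $\sigma$-finite measure $m$. It is **aperiodic** if the periodic and fixed points form a null set and each orbit is a null set. An entire field $X$ **realizes** $(T^t)$ if almost every orbit of $X$ is defined for all times and there is an isomorphism modulo null sets $\psi:(\Omega,m)\to(\mathbb R^3,\mathrm{Leb})$ such that
$$\psi(T^t\omega)=\phi_X^t(\psi(\omega))\qquad\text{for almost every }\omega\text{ and every }t\in\mathbb R .$$

**Theorem A.** *Every aperiodic flow preserving an infinite $\sigma$-finite measure is realized by an entire Beltrami field.*

Infinite mass and null orbits are clearly necessary. Ergodicity is not assumed. By taking countably many copies, we see that every aperiodic probability preserving flow occurs on an invariant set of volume one. This covers Bernoulli flows of any entropy in $(0,\infty]$, horocycle flows, and aperiodic flows with any ergodic decomposition.

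The fields we construct belong to the following class.

**Definition 1.2.** A vector field $X$ defined near a compact set $K$ is **gradient-like on $K$** if its zeros in $K$ are nondegenerate and there is a smooth function $f$ with $X\cdot\nabla f>0$ at all other points of $K$. We denote by $\mathscr G$ the set of entire Beltrami fields which are gradient-like on every compact set, with the topology of locally uniform convergence.

The shear flow $(\sin x_3,\cos x_3,0)$ lies in $\mathscr G$, with $f=x_1\sin x_3+x_2\cos x_3$. A field in $\mathscr G$ has no closed stream line and no bounded invariant set of positive volume. We will show that the realizations of any flow in Theorem A are dense in $\mathscr G$. This gives a hydrodynamical counterpart of the Oxtoby–Ulam theorem [OU].

**Theorem B.** *The set $\mathscr G$ is a Baire space. For $X$ in a dense $G_\delta$ subset of $\mathscr G$, almost every orbit is defined for all times, the flow is ergodic for the Lebesgue measure of $\mathbb R^3$, and almost every stream line is dense in $\mathbb R^3$, both in the future and in the past.*

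The obstacle to such global statements is KAM theory. A Runge-type approximation gives no information outside the compact set on which it is performed. If it creates a nondegenerate elliptic orbit there, the surrounding invariant tori survive all later small corrections, and ergodicity is lost. Our third result removes this obstacle.

**Theorem C.** *Let $K\subset\mathbb R^3$ be compact with connected complement. Let $X$ be a Beltrami field defined near $K$ and gradient-like on $K$. Then, on some neighborhood of $K$, the field $X$ is a $C^\infty$ limit of elements of $\mathscr G$.*

We claim no bound on the growth of these fields. In particular, we do not place them in the space of fields decaying like $1/|x|$ which is studied in [BFP]. Their invariant sets of positive volume are unbounded, so Theorem A does not address the problem in [BFP] of positive entropy on a bounded set.

## 2. Contributions to the state of the art

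Enciso and Peralta-Salas realized arbitrary knots and links as stream lines and invariant tubes of entire Beltrami fields [EP1, EP2]. With Romaniega, they proved that invariant tori and horseshoes occur almost surely in random Beltrami fields [EPR].

The closest work, and our starting point, is that of Berger, Florio and Peralta-Salas [BFP]. They construct entire Beltrami fields whose rescaled return maps are dense among the area preserving embeddings of the disk. Garrido and Martín have since found universal dynamics in celestial mechanics [GM].

These results on Beltrami fields describe particular regions of the fluid. Moreover, a field which is universal in the sense of [BFP] has KAM tori, so it is never ergodic. Exact realization of return maps is known when the metric may be adapted to the dynamics [EG, CMPP], a freedom which is absent here. The recent proofs of positive entropy for the standard map [O1, Sli] give chaos on a set of positive area, but elliptic islands remain for many parameters. We know of no earlier example of a steady Euler flow with a stream line dense in Euclidean $\mathbb R^3$.

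Theorem A is also a smooth realization theorem. On compact manifolds such theorems fail, even at zero entropy [O2]. The idea of avoiding the obstructions by cutting and stacking on an open manifold is due to Arnoux, Ornstein and Weiss [AOW], who worked on surfaces with no differential equation to satisfy. Our passage to the limit follows the usual scheme of such constructions, as in [AK].

Theorem C is modeled on the construction of holomorphic functions without critical points by Gunning–Narasimhan [GN] and Forstnerič [Fo]. From the latter we borrow the idea of enlarging a compact set by finitely many bumps chosen in advance. We also use Conley's Lyapunov functions [Co] and the exponential solutions of Sylvester and Uhlmann [SU]. The new ingredients are the boundary layer analysis of §5 and the connecting result of §6.1.

## 3. Structure of the proof

### 3.1 Tools from linear PDEs

**Theorem 3.1** ([EP2, Theorem 8.3]). *Let $K\subset\mathbb R^3$ be compact with connected complement. Every Beltrami field defined near $K$ is a limit of entire Beltrami fields in $C^k(K)$, for every $k$.*

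Such a set $K$ has arbitrarily small compact neighborhoods with connected complement, so the approximation also holds near $K$. By ellipticity, locally uniform convergence of Beltrami fields implies $C^\infty$ convergence.

**Theorem 3.2** ([SU]). *Let $q\in C_c^\infty(\mathbb R^3)$, let $B$ be a ball and let $k\ge0$. For all large $\xi\in\mathbb C^3$ with $\xi\cdot\xi=0$, the equation $\Delta w+qw=0$ has a solution $w=e^{\xi\cdot x}(1+r)$ on $B$ with $\|r\|_{C^k(B)}\le C/|\xi|$.*

For a vector field $V$, put $\mathcal BV=\nabla\operatorname{div}V+V+\operatorname{curl}V$. Then
$$(\operatorname{curl}-1)\,\mathcal BV=-(\Delta+1)V. \tag{3.1}$$
We write $\mathcal K$ for convolution with $-\cos|x|/(4\pi|x|)$. It is a right inverse of $\Delta+1$ on compactly supported fields.

At a zero of a Beltrami field the matrix $DX$ is symmetric and traceless, so a nondegenerate zero is a hyperbolic saddle. The shear flows associated with the three coordinate axes span a six-dimensional space whose values fill $\mathbb R^3$ at every point. By Sard's theorem, adding an arbitrarily small element of this space makes all zeros nondegenerate.

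### 3.2 Structure of the proof of Theorem C

We enlarge $K$ one ball at a time.

**Proposition 3.3.** *Let $K'$ be compact and let $O$ be an open ball whose boundary meets the unbounded component of $\mathbb R^3\setminus K'$. Let $X$ be an entire Beltrami field which is gradient-like on $K'\setminus O$. Then $X$ is a $C^\infty$ limit, near $K'\setminus O$, of entire Beltrami fields which are gradient-like on $K'$.*

To prove it, we add to $X$ a wave of large frequency $N$, exponentially small outside $O$ and exponentially large inside. The wave is almost a gradient, so it has no recurrence where it dominates.

The difficulty lies in the layer of thickness $1/N$ where the two fields are comparable. There an orbit can slide for a long distance along a wave front and then come back into the old region, possibly closing a loop. We therefore begin with a wave whose fronts are adapted to a Lyapunov function of $X$. That wave is controlled only in a thin shell. Finitely many further waves then turn the fronts into the circles of an explicit wave which is controlled throughout the ball.

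*Proof of Theorem C.* Being gradient-like is an open condition (Lemma 4.4). By Theorem 3.1, we may thus assume that $X$ is entire and gradient-like on a compact neighborhood $K^+$ of $K$. Let $B$ be a closed ball containing $K^+$.

Since $\mathbb R^3\setminus K$ is connected, there are distinct open balls $O_1,\dots,O_q$ of equal radius, with closures disjoint from $K$, which cover $B\setminus K^+$ and whose union with $\mathbb R^3\setminus B$ is connected. Number them so that $O_j$ meets
$$V_j=(\mathbb R^3\setminus B)\cup\bigcup_{i>j}O_i .$$
Then $V_j$ is connected and meets $\partial O_j$. The compact sets $K_j=\mathbb R^3\setminus V_j$ satisfy $K_{j-1}=K_j\setminus O_j$, $K_q=B$ and $K\subset\operatorname{int}K_0\subset K_0\subset K^+$.

After $q$ applications of Proposition 3.3 we obtain an entire field, close to $X$ on $K_0$, which is gradient-like on $B$. Repeat this along an exhaustion of $\mathbb R^3$ by balls, with errors decreasing fast enough. By Lemma 4.4 the limit lies in $\mathscr G$. ∎

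### 3.3 Structure of the proofs of Theorems A and B

For $X\in\mathscr G$, a ball is filled, up to a null set, by orbit segments which cross it. We match these segments with orbit segments of $(T^t)$. The abstract flow then prescribes in which order, and after which delays, the segments should be visited.

We realize these prescriptions by many thin tubes attached to the ball, which carry almost all the flux. Theorem C fills the space between the tubes without trapping any volume, so the construction can be repeated in a larger ball. This is carried out in §6, where the first field is an arbitrary element of $\mathscr G$.

*Proof of Theorem B.* Entire Beltrami fields form a Fréchet space. By Lemma 4.4, $\mathscr G$ is a $G_\delta$ subset of it, hence a Baire space.

Given a ball and an integer $k$, consider the condition that the orbits of all its points, outside a set of volume less than $1/k$, exist for $|t|\le k$. This condition is open. Hence completeness of almost every orbit is a $G_\delta$ condition.

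A field with this property is ergodic if and only if
$$\sup\Big\{\Big|\int gu\Big| : \|g\|_{L^\infty}\le1,\ \operatorname{div}(gX)=0\Big\}<\frac1k$$
for all $k$ and all $u$ in a countable dense set of $L^1$ functions of mean zero. By weak-$*$ compactness, each of these conditions is open.

Thus the ergodic fields form a $G_\delta$ set. It is dense, since it contains the realizations of the suspension of the two-sided Markov shift of the simple random walk on $\mathbb Z$. Finally, an ergodic flow whose orbits are null is conservative. So almost every orbit visits every ball at arbitrarily large positive and negative times. ∎

## 4. Elements of Conley theory

An **$\varepsilon$-orbit** of $X$ is a $C^1$ curve $\gamma$ with $|\dot\gamma-X(\gamma)|\le\varepsilon$. A **cycle** is a compact set which is a Hausdorff limit of periodic $\varepsilon_n$-orbits with $\varepsilon_n\to0$. Cycles are connected and invariant.

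Conley's theorem [Co] states that a flow on a compact metric space has a continuous function which increases strictly along every orbit outside the chain recurrent set. For the flow on a compact invariant set $\Lambda$, every chain recurrent point lies on a cycle contained in $\Lambda$.

**Lemma 4.1.** *If the zeros of $X$ in a compact set $K$ are nondegenerate and all cycles in $K$ consist of zeros, then $X$ is gradient-like on $K$.*

*Proof.* Cut off $X$ away from $K$ so that its flow $\phi^t$ is complete. It suffices to find, for each $x\in K$ with $X(x)\ne0$, a function $f_x$ such that $X\cdot\nabla f_x$ is nonnegative on $K$ and positive at $x$. A countable sum of such functions with small weights then concludes.

Suppose first that $\phi^u(x)\notin K$ for some $u\in\mathbb R$. Take a bump function $\chi$ at $x$ with $\phi^u(\operatorname{supp}\chi)\cap K=\emptyset$. Then
$$f_x=\int_0^u\chi\circ\phi^{-t}\,dt\qquad\text{satisfies}\qquad X\cdot\nabla f_x=\chi\ \text{ on }K. \tag{4.1}$$

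Now let $x$ lie in the maximal invariant set $\Lambda\subset K$, and let $g$ be Conley's function on $\Lambda$. It increases strictly along all nonconstant orbits. Choose $u$ so that $\int_u^{u+1}g(\phi^tx)\,dt$ is not the value of $g$ at a zero, and let $J$ be a small closed interval around this number.

If $\tilde g$ is smooth and close enough to $g$ on $\Lambda$, then $g_1=\int_u^{u+1}\tilde g\circ\phi^t\,dt$ satisfies $X\cdot\nabla g_1>0$ on $\Lambda\cap g_1^{-1}(J)$. Take $\rho$ with $\rho'\ge0$, $\operatorname{supp}\rho'\subset J$ and $\rho'(g_1(x))>0$. The derivative of $\rho\circ g_1$ along $X$ is nonnegative near $\Lambda$ and positive at $x$. Adding large multiples of finitely many functions (4.1) makes it nonnegative on $K$. ∎

In the boundary layers our functions will fail to increase on small sets. The following notion allows for this.

**Definition 4.2.** Let $L$ be compact. A **plug** for $(X,f,L)$ is a pair of compact sets $(P,P^+)$ with $P\subset\operatorname{int}P^+$ such that:

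- **(P1)** for some $\varepsilon>0$, the function $f$ gains at least $\varepsilon$ along every $\varepsilon$-orbit segment which stays in $P^+$ and within distance $\varepsilon$ of $L$, starts in $P$ and ends on $\partial P^+$;
- **(P2)** for every field $C^1$-close to $X$, all cycles in $P^+$ consist of zeros.

We say that $f$ **controls** $X$ on $L$ if there are finitely many plugs, with the sets $P^+$ disjoint, such that $X\cdot\nabla f>0$ on $L$ outside the interiors of the sets $P$.

Control persists under $C^1$-small changes of $X$ and $f$ near $L$ and the plugs.

**Lemma 4.3.** *If $f$ controls $X$ on $L$, then all cycles in $L$ consist of zeros.*

*Proof.* Let $\varepsilon$ be small, and consider a periodic $\varepsilon$-orbit close to $L$ which is contained in no set $P^+$. Follow it from a point outside all these sets. The function $f$ increases strictly until the curve reaches some $P$. It then has a net gain before the curve next reaches $\partial P^+$, and so on. This contradicts periodicity. Hence every cycle in $L$ lies in some $P^+$, and (P2) applies. ∎

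**Lemma 4.4.** *Let $X$ be a Beltrami field which is gradient-like on $K$, with function $f$.*

1. *The function $f$ controls $X$ on $K$, with plugs made of arbitrarily small balls around the zeros.*
2. *There is a compact neighborhood $K^+$ of $K$ such that every Beltrami field close to $X$ near $K^+$ is gradient-like on $K^+$.*
3. *The orbit of almost every point of $K$ leaves $K$ in both time directions.*

*Proof.* Let $P\subset P^+$ be the balls of radii $r\ll r_0$ around a zero. Hyperbolicity gives (P2) for small $r_0$. In passing from radius $r_0/2$ to radius $r_0$ near $K$, the function $f$ gains an amount independent of $r$. Its oscillation on $P$ is $O(r)$. This gives (P1).

The same plugs work on a small neighborhood of $K$ and for nearby fields, so (2) follows from Lemmas 4.3 and 4.1. A half-orbit contained in $K$ converges to a zero, hence lies on an invariant manifold of a saddle. This proves (3). ∎

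**Lemma 4.5.** *Let $e$ be a nowhere vanishing vector field near a closed disk $D$ in a surface. For every smooth $\lambda$, the equation $\partial_eh=\lambda$ has a smooth solution near $D$. Moreover, $e$ has a first integral without critical points near $D$.*

*Proof.* By the Poincaré–Bendixson theorem, every orbit leaves a slightly larger disk. A partition of unity and formula (4.1) then give $h$. Taking $\lambda=-\operatorname{div}e$ makes $\exp(h)\,e$ divergence-free, and its stream function is the required first integral. ∎

## 5. Proof of Proposition 3.3

### 5.1 The setting

By Lemma 4.4 we may assume that all zeros of $X$ are nondegenerate, and we may replace $O$ by a slightly smaller ball. It then suffices to approximate $X$ near a given compact subset of $K'\setminus\overline O$. Let $\Sigma=\partial O$, with inner normal $n$. We choose $O$ so that:

- $\Sigma$ contains no zero of $X$ and no arc of an orbit;
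- $0$ is a regular value of $X\cdot n$ on $\Sigma$.

Almost every sphere has these properties. Indeed, a sphere containing an arc contains its osculating circles, and every arc meets one of countably many fixed planes. So these spheres lie in countably many smooth three-parameter families. The second property follows from parametric transversality, since $(|x-x_0|-\rho,\ X(x)\cdot(x-x_0))$ is a submersion in $(x_0,\rho)$ wherever $X(x)\ne0$.

An orbit contained in $(K'\setminus O)\cup\Sigma$ is contained in $K'\setminus O$. By §4, the field $X$ is therefore gradient-like on a neighborhood of this union. The set $\Gamma=\{X\cdot n=0\}\subset\Sigma$ is a finite union of disjoint closed curves.

Take a path from $\Sigma$ to infinity which avoids $K'$, and keep the part after its last point $p$ in $\overline O$. Moving $p$ slightly, we have $p\notin\Gamma$. Let $D\subset\Sigma$ be the complement of a small open cap around $p$, so that $\Gamma\cup(K'\cap\Sigma)\subset\operatorname{int}D$.

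Write $z$ for the signed distance to $\Sigma$, positive in $O$, and $y$ for the radial projection onto $\Sigma$. We identify concentric spheres through $y$. For a small $z_0>0$, let $\ell$ be the union of the path with the segment $\{y=p,\ 0\le z\le z_0\}$, and put
$$K^*=K'\cup\{y\in D,\ |z|\le z_0\},\qquad L_\zeta=K^*\cap\{z\le\zeta\}.$$
Then $K^*\cap\ell=\emptyset$, every point of $K^*$ with $|z|\le z_0$ has $y\in D$, and $X$ is gradient-like on $L_0$.

Each of the open sets
$$\mathbb R^3\setminus\ell,\qquad \{z<\zeta\}\setminus\ell\quad(0<\zeta<z_0) \tag{5.1}$$
is exhausted by compact sets with connected complement, to which Theorem 3.1 applies.

**Definition 5.1.** Let $X$ be an entire Beltrami field, let $0\le\zeta<z_0$, and let $e$ be a unit vector field tangent to the sphere $\{z=\zeta\}$, defined near $D$. The quadruple $(X,f,\zeta,e)$ is **admissible** if $f$ controls $X$ on $L_\zeta$ with plugs in $\{z<\zeta\}\setminus\ell$, and if the functions $a=X\cdot e$ and $b=\nabla f\cdot e$ on that sphere satisfy, near $D$,
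$$a>0\ \text{ on }\overline{\{b>0\}},\qquad a<0\ \text{ on }\overline{\{b<0\}}. \tag{C}$$

Condition (C) says that $f$ does not decrease when one slides along $e$ in the direction imposed by $X$. It is stable under small changes of $X$. The next lemma is proved in Appendix A.

**Lemma 5.2.** *For the given field $X$, there is an admissible quadruple $(X,f,0,e_0)$.*

### 5.2 Adding one wave

Let $(X,f,\zeta,e)$ be admissible. In §§5.2–5.3 we shift $z$ so that $\zeta=0$, and $O,\Sigma,p$ refer to the corresponding concentric sphere. We use two kinds of phase.

**Case I.** The field $e$ is arbitrary. Take a first integral $\theta$ of $e$ from Lemma 4.5, and put $\kappa=|\nabla_\Sigma\theta|$ and $\Phi=\kappa(y)z+i\theta(y)$.

**Case II.** Place the origin at $p$. Let $n_0=n(p)$, fix a unit vector $n_1\perp n_0$, let $\rho$ be the radius of $O$, and put
$$\Phi(x)=\frac{(n_0+in_1)\cdot x}{|x|^2}-\frac1{2\rho}.$$
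Then $O=\{\operatorname{Re}\Phi>0\}$. Since inversion is conformal, $\nabla\Phi\cdot\nabla\Phi=0$ and $\nabla\Phi\neq0$. Put $\theta=\operatorname{Im}\Phi|_\Sigma$ and $\kappa=|\nabla_\Sigma\theta|$. Let $e_*$ be a unit field tangent to the level curves of $\theta$. It is the same for all the concentric spheres. Case II is used when $e=e_*$.

In both cases $\Phi=\kappa z+i\theta+O(z^2)$ near $D$. The following lemma is proved in Appendix B.

**Lemma 5.3.** *In Case I, fix $M>0$ and let $\mathcal U=\{Nz<M+2\}$. In Case II, let $\mathcal U$ be any relatively compact open subset of $\mathbb R^3\setminus\{p\}$. There is a smooth amplitude $A$ such that, for large $N$, with $G=N^{-1}Ae^{N\Phi}$, there is a Beltrami field on $\mathcal U$ of the form*
$$Y=\nabla\operatorname{Re}G+R,\qquad N|R|+|\nabla R|\le C(1+N|G|).$$
*Both $G$ and $Y$ tend to zero in $C^\infty$ on compact subsets of $\mathcal U\cap\{z<0\}$. In Case I, $A$ is supported near $D$ and equals $1/\kappa$ on a neighborhood of $K^*\cap\Sigma$. In Case II, $A$ does not vanish on $\overline O\setminus\{p\}$.*

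In Case II we take $\mathcal U$ to contain $K^*$, the plugs, and a large compact subset of $\mathbb R^3\setminus\ell$ with connected complement.

**Proposition 5.4.** *For large $M$ and then large $N$, there is a function $F$ which controls $X'=X+Y$ on $L_{M/N}$ in Case I, and on $K^*$ in Case II. Its plugs lie in $\{Nz<M-1\}\setminus\ell$. Where $Nz\ge M-1$ one has $F=f+\operatorname{Re}G-h/N$, with $h$ smooth and independent of $M$ and $N$.*

*Proof.* Put $e^\perp=\nabla_\Sigma\theta/\kappa$ and $\mathbf m=n+ie^\perp$. Functions and frames on $\Sigma$ are extended radially. For a real vector $V$, write $[V]=V\cdot n-iV\cdot e^\perp$, so that $V=\operatorname{Re}([V]\mathbf m)+(V\cdot e)e$. On $\Sigma$, set $\alpha=[X]$ and $\beta=[\nabla f]$. Near $D$ we have
$$X\cdot\nabla f=\operatorname{Re}(\bar\alpha\beta)+ab>0. \tag{5.2}$$
By Lemma 4.5 applied to $e^\perp$, there is a function $s(y)$ whose gradient is a positive multiple of $e$. Finally, put
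$$E=\kappa Ae^{N\Phi},\qquad v=\alpha+E .$$
When $Nz$ is bounded,
$$\nabla G=E\mathbf m+O(1/N),\qquad X'=\operatorname{Re}(v\mathbf m)+ae+O(1/N), \tag{5.3}$$
and the gradients of the error terms are $O(1)$.

*Step 1: a complex multiplier.* We claim that there is a smooth function $\mu(y)$ near $D$, with $\operatorname{Re}\mu>0$, such that
$$q(y,v)=\operatorname{Re}\mu\,|v|^2+\operatorname{Re}\big(\bar v(\beta-\mu\alpha)\big)+ab\qquad(v\in\mathbb C)$$
is positive except when $b(y)=0$ and $v=0$. These requirements are convex in $\mu$, so it suffices to satisfy them locally.

Near a point where $b=0$, inequality (5.2) allows us to take $\mu=\beta/\alpha$, since $ab\ge0$ by (C). At a point where $b\ne0$ we have $ab>0$, and we need the open condition
$$|\beta-\mu\alpha|^2<4ab\operatorname{Re}\mu .$$
If $\alpha=0$, take $\mu$ real and large. Otherwise write $\beta/\alpha=c+ic'$. If $c\neq0$, take $\mu=|c|+ic'$. The condition is then trivial for $c>0$, and it is exactly (5.2) for $c<0$. If $c=0$, take $\mu=\varepsilon+ic'$ with $\varepsilon$ small. This proves the claim.

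Let $Z=\{y\in D:b=0\}$. Choose small compact neighborhoods $Z_1$ of $Z$ and $Z_2$ of $Z_1$ in $\Sigma$, with $\alpha\ne0$ on $Z_2$. Define
$$F=f+\operatorname{Re}(\tilde\mu G)-h/N .$$
Here $h$ is a smooth function, depending only on $y$ near $D$, which is chosen in Step 3. The multiplier is $\tilde\mu=\mu+(1-\mu)\chi(Nz/M_0)$, where $\mu$ has been extended smoothly to $\mathbb R^3$, and $\chi$ increases from $0$ to $1$ on $[1,2]$. The new plug will be
$$P=\{y\in Z_1,\ |v|\le r\},\qquad P^+=\{y\in Z_2,\ |v|\le r_0\},$$
both sets being taken near $\Sigma$. We fix the constants in this order: $r_0$ small, $M_0$ large, $r\ll r_0$, $M>2M_0+1$, and $N$ large. On $P^+$, the modulus $|E|$ is bounded above and below, so $|Nz|<M_0$ there.

*Step 2: monotonicity outside the plugs.* The old plugs remain plugs, because $X'\to X$ and $F\to f$ near them. We consider three regions.

For $Nz\le-M_0$, we have $|Y|+|\nabla(F-f)|\le Ce^{-cM_0}+o(1)$. So $X'\cdot\nabla F>0$ on $K^*$ outside the interiors of the old sets $P$.

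For $|Nz|\le M_0$, formula (5.3) gives $[\nabla F]=\beta+\mu E+O(1/N)$ and $\nabla F\cdot e=b+O(1/N)$. Hence
$$X'\cdot\nabla F=q(y,v)+O(1/N). \tag{5.4}$$
This is positive on $K^*\setminus\operatorname{int}P$ for large $N$.

For $M_0\le Nz\le M$, the derivative of $\tilde\mu$ contributes $O(|E|/M_0)$ to $\nabla F$. Thus
$$X'\cdot\nabla F\ge(\operatorname{Re}\tilde\mu-C/M_0)|E|^2-C|E|-C>0,$$
since $|E|\ge ce^{cM_0}$.

In Case II we must also treat the rest of $K^*\cap O$. There $\tilde\mu=1$, and $|\nabla\operatorname{Re}G|$ is comparable to $|e^{N\Phi}|$, because $\nabla\Phi$ is a nonzero null vector and $A\ne0$. So $X'\cdot\nabla F\ge c|e^{N\Phi}|^2-C|e^{N\Phi}|>0$.

*Step 3: the choice of $h$.* Near $P^+$ we have $\nabla v=N\kappa E\mathbf m+O(1)$. Hence $(v,Ns)$ are local coordinates at scale $1/N$, with uniform bounds. The set $S=\{v=0\}$ is thus a union of curves parametrized by $s$.

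On $S$ we have $N\Phi=\log(-\alpha/(\kappa A))$ for a local branch of the logarithm. So $Nz=z_1(y)+O(1/N)$, where $z_1=\kappa^{-1}\log|\alpha/(\kappa A)|$. Differentiating along $S$ in the coordinates $(\theta,s,z)$ gives
$$\kappa\frac{dz}{ds}+i\frac{d\theta}{ds}=\frac1N\Big(\partial_s\log\frac{\alpha}{\kappa A}-z_1\partial_s\kappa\Big)(y)+O(N^{-2}).$$
The right side does not depend on the branch. Since $F=f-N^{-1}\big(\operatorname{Re}(\mu\alpha)/\kappa+h\big)$ on $S$, we obtain
$$\frac{dF}{ds}=\partial_sf(y)+\frac{\lambda(y)-\partial_sh(y)}N+O(N^{-2}),$$
where $\lambda$ is smooth near $Z_2$ and independent of $N$ and $h$. By Lemma 4.5, we can choose $h$ with $\partial_sh=\lambda$ near $Z_2$. Then
$$\frac{dF}{ds}=\frac{b(y)}{|\nabla_\Sigma s|}+O(N^{-2})\qquad\text{along }S. \tag{5.5}$$

*Step 4: property (P1).* Let $\pi$ be the projection of $P^+$ onto $S$ at constant $s$. It moves a point by at most $C|v|/N$. Consider an $\varepsilon$-orbit segment $x(t)$ as in (P1), with $\varepsilon$ small in terms of $N$, and cut it at its last point in $P$.

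On the first part, (5.3) gives $\dot s=|\nabla_\Sigma s|\,a+O(1/N)$. By (C) and compactness, $|a|$ is bounded below where $b\neq0$, and $a$ has the sign of $b$ there. Therefore $b(y(\pi x))\,\dot s\ge0$.

By (5.5), the function $F\circ\pi$ loses at most $O(N^{-2})$ on this part. Indeed, the integral of the error term depends only on the endpoints of the projected path, and $s$ is bounded. Both endpoints lie in $P$, so $F$ loses at most $Cr/N$.

On the second part, $F$ increases by Step 2. Either $|v|$ passes from $r_0/2$ to $r_0$, which takes time at least $c/N$, or $y$ passes from $Z_1$ to $\partial Z_2$, which takes time at least $c$. During these passages, $q$ is bounded below independently of $r$. So $F$ gains at least $c'/N$, with $c'$ independent of $r$. Taking $r$ small proves (P1).

*Step 5: property (P2).* Use the time $Nt$ and the coordinates $u=v/\sqrt{-\alpha}$ and $\sigma=Ns$, continuing the square root along orbits. By (5.3), the equations of motion are
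$$u'=\kappa|\alpha|\,\bar u+O(|u|^2)+O(1/N),\qquad\sigma'=|\nabla_\Sigma s|\,a+O(1/N).$$
Their Jacobian matrix in $(\operatorname{Re}u,\operatorname{Im}u,\sigma)$ is
$$\operatorname{diag}(\kappa|\alpha|,\,-\kappa|\alpha|,\,0)+O(r_0+1/N).$$
The same holds for every field sufficiently $C^1$-close to $X'$. Let $\Lambda\subset P^+$ be a cycle of such a field.

We show that $s$ is locally injective on $\Lambda$. Let $(\delta_+,\delta_-,\delta_0)$ be the difference of the coordinates of two distinct nearby orbits in $\Lambda$, with $\delta_0=0$ at time zero. Reversing time if necessary, assume that $|\delta_+|\ge|\delta_-|$ initially. The cone $|\delta_+|\ge\max(|\delta_-|,|\delta_0|)$ is forward invariant, and within it the two points stay in a common chart. So $|\delta_+|$ grows exponentially, which contradicts the bound $|u|\le Cr_0$.

A continuum which embeds locally in $\mathbb R$ is a point, an arc or a circle. A circle carries no locally injective continuous real function. Hence $s$ is injective on $\Lambda$.

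If $\Lambda$ contained a nonconstant orbit, it would contain a point $x$ with $\dot s\ne0$. Periodic $\varepsilon$-orbits approximating $\Lambda$ would cross the level $\{s=s(x)\}$. They could do so only near $x$, hence always in the same direction, which is impossible. This proves (P2). ∎

### 5.3 Changing the direction of the fronts

**Lemma 5.5.** *In Case I, let $e'$ be a unit tangent field transverse to $e$ near $D$. For large $M$ and then large $N$, one can modify $F$ in $\{Nz>M-1\}$ so that it still controls $X'$ on $L_{M/N}$, and (C) holds for $(X',F,e')$ on the sphere $\{Nz=M\}$.*

*Proof.* Condition (C) does not depend on the sign of $e'$, so assume that $e'\cdot e^\perp>0$. Here $E=e^{N\kappa z}e^{iN\theta}$. Write $N\theta(y)=k\pi+\varphi$ with $0\le\varphi\le\pi$. Let $y_-$ and $y_+$ be the nearby points of the $e'$-orbit of $y$ at which $N\theta$ equals $k\pi$ and $(k+1)\pi$.

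Take a nondecreasing function $\rho$, equal to $0$ on $[0,\eta]$ and to $1$ on $[\pi-\eta,\pi]$, which is $O(\eta)$-close in $C^1$ to $(1-\cos\varphi)/2$. The function
$$\widehat F(y,z)=(1-\rho(\varphi))F(y_-,z)+\rho(\varphi)F(y_+,z)$$
is smooth. Since $F=f+|E|\cos(N\theta)/(N\kappa)-h/N$, for large $N$ we have
$$N|\widehat F-F|+|\nabla(\widehat F-F)|\le C\eta|E|+C\qquad(M-1\le Nz\le M),$$
with $C$ independent of $\eta$ and $M$. Pass from $F$ to $\widehat F$ by a fixed cutoff in $Nz-M$. The derivative of the new function along $X'$ is at least $(1-C\eta)|E|^2-C|E|-C$. This is positive for small $\eta$ and large $M$.

On the sphere $\{Nz=M\}$,
$$\partial_{e'}\widehat F=N\rho'(\varphi)\,\partial_{e'}\theta\,\big(F(y_+,z)-F(y_-,z)\big).$$
This function is supported in $\eta\le\varphi\le\pi-\eta$, and its sign is $(-1)^{k+1}$ wherever it is nonzero. On the same set,
$$X'\cdot e'=(-1)^{k+1}|E|\sin\varphi\;(e^\perp\cdot e')+O(1)$$
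is nonzero and has that sign, once $M$ is large. ∎

### 5.4 End of the proof

Write $e_*$ as the rotation of $e_0$ by a smooth angle $\vartheta$ near $D$. Let $J$ be a multiple of $4$ with $|\vartheta|/J<\pi/2$, and let $e_j$ be the rotation of $e_0$ by $j(\pi/2+\vartheta/J)$. Consecutive fields are transverse, and $e_J=e_*$.

Start from Lemma 5.2. Proposition 5.4, Lemma 5.5 and approximation on the sets (5.1) turn an admissible quadruple with direction $e_j$ into one with direction $e_{j+1}$. The increase of $\zeta$ and the change of the field near the given compact set are as small as we wish.

After $J$ steps, apply Case II and approximate once more. We obtain an entire Beltrami field which is controlled on $K^*\supset K'$. A last small perturbation makes its zeros nondegenerate. By Lemmas 4.3 and 4.1, it is gradient-like on $K'$. This proves Proposition 3.3, and hence Theorem C. ∎

## 6. Proof of Theorem A

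All balls in this section are closed and centered at the origin. For $X\in\mathscr G$ and a ball $K$, a **crossing** is an orbit segment whose interior lies in $\operatorname{int}K$ and whose two ends meet $\partial K$ transversally.

The entry points of the crossings form an open set $I(X,K)\subset\partial K$, on which the crossing time $\tau$ is smooth. We give this set the flux measure $\nu=|X\cdot n|\,dS$. The volume along the crossings is then $d\nu\,dt$. By Lemma 4.4(3) and Sard's theorem, the crossings fill $K$ up to a null set.

### 6.1 Realizing itineraries by thin tubes

An **itinerary** consists of numbers $w,H>0$, a finite (possibly empty) list of closed smooth disks $Q_j\subset I(X,K)$ of flux $w$, and increasing times $t_j$. We require that the intervals $[t_j,\,t_j+\max_{Q_j}\tau]$ be disjoint and contained in $(0,H)$.

**Proposition 6.1.** *Let $X\in\mathscr G$. Consider finitely many itineraries $(w_i,H_i,(Q_{ij},t_{ij})_j)$ whose disks are all disjoint, and let $\eta>0$. There are a ball $K'$, whose radius exceeds that of $K$ by at least one, a field $X'\in\mathscr G$ with $\|X'-X\|_{C^1(K)}<\eta$, and disjoint compact sets $I_i\subset I(X',K')$ of flux greater than $w_i-\eta$, such that for every $x\in I_i$:*

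1. *the crossing issued from $x$ has duration within $\eta$ of $H_i$;*
2. *$\phi_{X'}^{t_{ij}+u}(x)$ is within $\eta$ of $\phi_X^u(Q_{ij})$ for $0\le u\le\min_{Q_{ij}}\tau$.*

*Proof.* *Step 1: a smooth model.* Let $D_i$ be a planar disk of area $w_i$, and parametrize each $Q_{ij}$ by $D_i$ so that area corresponds to flux. For large $K'$, there are disjoint volume preserving embeddings
$$\Psi_i:D_i\times[0,H_i]\to K'$$
with the following properties. The curve $\Psi_i(y,\cdot)$ starts and ends transversally on $\partial K'$, and otherwise lies in $\operatorname{int}K'$. It meets $K$ exactly in the crossings issued from the points $y\in Q_{ij}$, which it enters at the times $t_{ij}$. Finally, the field $Z=\partial_t\Psi_i$ equals $X$ near $K$.

Indeed, the missing pieces are solid cylinders whose end germs are prescribed, with compatible orientations. Embed them as thin handles along disjoint arcs outside $K$, so that their volumes are smaller than required. Inflate each handle along its side until it has the required volume. Then Moser's theorem [Mo], relative to neighborhoods of the two ends, makes the parametrization volume preserving. We extend each $\Psi_i$ slightly beyond its ends.

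*Step 2: solving the equation to second order along an orbit.* Fix a core curve $\{y=y_0\}$. In the coordinates $(y,t)$, consider
$$W_0=\big(1+c(t)\cdot(y-y_0)\big)\partial_t+\omega(t)\,J(y-y_0)\cdot\partial_y,$$
where $J$ is the rotation by $\pi/2$. On the core, $W_0=Z$ and $\operatorname{div}W_0=0$.

The derivative of $W_0-Z$ on the core has eigenvalues $0,\pm i\omega$. If it is symmetric for the Euclidean metric, then $\omega=0$. It is then nilpotent and symmetric, so $c=0$ too. Thus $(c,\omega)\mapsto\operatorname{curl}(W_0-Z)$ is an isomorphism of $\mathbb R^3$ at each point of the core. Hence there is a unique choice of $(c,\omega)$ for which $R=\operatorname{curl}W_0-W_0$ vanishes on the core.

Take a positive orthonormal frame $(e_1,e_2,e_3)$ along the core, with $e_3$ tangent, and normal coordinates $(\xi_1,\xi_2)$. Let $(R_1,R_2,R_3)$ be the part of $R$ which is linear in $\xi$. As $\operatorname{div}R=-\operatorname{div}W_0$ vanishes on the core, we have $\partial_1R_1+\partial_2R_2=0$. So there are quadratic forms $q_k(\xi)$, depending linearly on $(R_1,R_2,R_3)$, with
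$$(\partial_2q_3,\,-\partial_1q_3,\,\partial_1q_2-\partial_2q_1)=-(R_1,R_2,R_3).$$
The field $W=W_0+\sum q_ke_k$ satisfies
$$\operatorname{curl}W-W=O(|y-y_0|^2),$$
and its derivatives are bounded uniformly in $y_0$. Near $K$ all the corrections vanish, so $W=X$ there.

*Step 3: many tubes.* Fix a periodic packing of the plane by disjoint closed round disks, with density close to one. Scale it by $\delta$, and keep the disks lying in a fixed large compact subset of $\operatorname{int}D_i$. Let $K^\delta$ be the union of $K$ with the tubes over these disks. It has the homotopy type of a graph, so its complement is connected by Alexander duality.

Define $W$ on a slight enlargement of each tube by Step 2, and put $W=X$ near $K$. Cutting off $\operatorname{curl}W-W$ outside the tubes at scale $\delta$ gives a field $R^\delta$. It vanishes on a fixed neighborhood of $K$ and satisfies $|R^\delta|\le C\delta^2$ and $|\nabla R^\delta|\le C\delta$. By (3.1),
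$$X^\delta=W+\mathcal B\mathcal KR^\delta$$
is a Beltrami field near $K^\delta$. Schauder estimates give
$$\|X^\delta-W\|_{C^0}\le C\|R^\delta\|_{C^{1/2}}\le C\delta^{3/2}.$$
Moreover, $X^\delta\to X$ in $C^\infty$ near $K$.

Along an orbit of $X^\delta$ in a tube, the coordinate $t$ has derivative $1+O(\delta)$, and $|y-y_0|$ has derivative $O(\delta^{3/2})$. Shrink the initial disk of each tube by a fixed factor close to one, and let $I_i\subset\partial K'$ be the union of the resulting disks. For small $\delta$, the orbits issued from $I_i$ stay in their tubes. They satisfy (1) and (2), and the flux of $I_i$ is as required.

*Step 4: globalization.* An orbit which contains a point of $K^\delta\setminus K$ follows $Z$ up to an error $O(\delta)$ for as long as it stays in $K^\delta$. It must therefore leave $K^\delta$, at the latest at the end of the box. So all cycles in $K^\delta$ lie in $K$. By §4, $X^\delta$ is gradient-like on $K^\delta$ for small $\delta$.

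Theorem C now gives $X'\in\mathscr G$ arbitrarily close to $X^\delta$ on $K^\delta$, and the conclusions persist. ∎

### 6.2 Codings

Fix $(\Omega,m,T^t)$ as in Theorem A, and discard the periodic and fixed points.

A **stack** is a Borel family of disjoint nondegenerate compact orbit segments. By invariance, the restriction of $m$ to their union has the form $d\nu\,dt$, for a measure $\nu$ on the initial points. We call $\nu$ the flux. It has no atoms, and it is preserved by injective Borel maps which move points along orbits.

We use Slutsky's theorem [Slu]: for every $L>0$, a free Borel flow has a Borel section $S$ which cuts each orbit into consecutive **gaps** of length $L$ or $\sqrt2L$. The flux on $S$, defined in the same way, is $\sigma$-finite, infinite and without atoms.

To **code** a Borel family of crossings is to identify it with a stack, preserving flux and time. A **coding** of $(X,K)$ codes almost all crossings. We regard it as a measure preserving injection $\psi:\Omega_\psi\to K$, where $\Omega_\psi\subset\Omega$ is the union of the segments.

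**Lemma 6.2.** *If a Borel family of crossings has been coded, this extends to a coding of $(X,K)$. In particular, codings exist.*

*Proof.* Divide the remaining crossings into countably many families of bounded duration, and treat these in turn. At each stage, take a section whose gaps are longer than the crossings to be coded.

The segments already used have finite measure and finite flux, so the closed gaps meeting them have finite total measure. The other gaps therefore have infinite flux. By the isomorphism theorem for measure spaces, almost all the new entry points can be mapped injectively to initial points of these gaps, preserving flux. Extend this map along the orbits. ∎

**Proposition 6.3.** *Let $X\in\mathscr G$ and let $\psi$ be a coding of $(X,K)$. Let $B\supset\Omega_\psi$ have finite measure, and let $k,\varepsilon>0$. There are a ball $K'$, larger in radius by at least one, a field $X'\in\mathscr G$ with $\|X'-X\|_{C^1(K)}<\varepsilon$, and a coding $\psi'$ of $(X',K')$ such that, outside a set of measure $\varepsilon$:*

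1. *for $\omega\in B$, the arc $T^{[-k,k]}\omega$ lies in the interior of a segment of $\psi'$;*
2. *for $\omega\in\Omega_\psi$, one has $|\psi'(\omega)-\psi(\omega)|<\varepsilon$.*

*Proof.* *Step 1: long gaps.* Given a section $S$, call $\omega\in B$ bad if $S$ meets $T^{[-k-1,k+1]}\omega$, or meets a segment of $\psi$ containing $\omega$. An orbit interval of length $l$ meets $T^uS$ for a proportion at most $l/L$ of the values $u\in[0,L]$. By Fubini's theorem and dominated convergence, we can choose $L$ large and shift $S$ so that the bad set has measure less than $\varepsilon/4$.

A **visit** of a gap is a segment of $\psi$ contained in its interior. Almost every gap has finitely many visits, because $\psi$ has finite flux. So there are a set $S^*\subset S$ of finite flux, a number $\gamma>0$ and a compact set $I^*\subset I(X,K)$ with the following properties:

- the gaps over $S^*$ cover $B$ up to measure $\varepsilon/4$;
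- they have a bounded number of visits, all with entry points in $I^*$;
- their visits are separated by time at least $\gamma$ from each other and from the ends of the gap.

*Step 2: finitely many itineraries.* Let $\eta<\min(\gamma,1)/10$ be small. Cover $I^*$, up to zero flux, by finitely many disjoint open topological disks in $I(X,K)$, which we call cells. Take them so small that, for $y,y'$ in the same cell,
$$|\tau(y)-\tau(y')|<\eta,\qquad|\phi_X^uy-\phi_X^uy'|<\eta\quad\text{for }0\le u\le\min(\tau(y),\tau(y')).$$

Up to a null set, partition $S^*$ into finitely many sets $S_i$ of positive flux such that, over $S_i$, the gap length $L_i$ and the list of visited cells are constant, and the $j$-th visit begins within $\eta$ of a constant time $t_{ij}$.

Put $w_i=(1-\eta)\nu(S_i)$ and $H_i=L_i-2\eta$. Distinct visits are distinct crossings. Hence the sum of $w_i$ over the pairs $(i,j)$ which use a given cell is less than the flux of that cell. We can therefore choose disjoint disks $Q_{ij}$ of flux $w_i$ in the corresponding cells. These data are itineraries.

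*Step 3: the new coding.* Apply Proposition 6.1 with a tolerance smaller than $\varepsilon$, $\eta$ and all the numbers $\eta\nu(S_i)$. After reducing $I_i$, its flux lies between $(1-2\eta)\nu(S_i)$ and $\nu(S_i)$. Identify it with a subset of $S_i$, preserving flux.

The crossings issued from $I_i$ have durations in $(L_i-3\eta,L_i)$, so this codes them by initial parts of gaps. Lemma 6.2 extends the identification to a coding $\psi'$.

The unused gaps over $S^*$ have measure at most $4L\eta\,\nu(S^*)$, which is less than $\varepsilon/4$ for small $\eta$. Property (1) holds at every point of $B$ which is not bad and lies in a used gap.

Let $\omega\in\Omega_\psi$ be such a point. It lies in some visit $j$ of a gap over some $S_i$. Thus $\psi(\omega)=\phi_X^u(y)$ with $y$ in the cell containing $Q_{ij}$, and
$$\psi'(\omega)=\phi_{X'}^{t_{ij}+u'}(x),\qquad x\in I_i,\quad|u'-u|<\eta .$$
Discard the points for which $u$ is within $2\eta$ of $0$ or of $\tau(y)$. They have measure at most $4\eta\,\nu(I(X,K))$. For the others, $|\psi'(\omega)-\psi(\omega)|\le(2+\sup_K|X|)\,\eta$. Taking $\eta$ small proves (2). ∎

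### 6.3 Passing to the limit

Fix sets $B_j$ of finite measure which cover $\Omega$ and whose indicators span a dense subspace of $L^1(m)$. Fix also a countable dense family $\mathcal D\subset C_c(\mathbb R^3)$.

Start with any $X_1\in\mathscr G$, any ball $K_1$ and any coding $\psi_1$. Given $(X_k,K_k,\psi_k)$, apply Proposition 6.3 with $k$, with a number $\varepsilon_k$ specified below, and with
$$B^{(k)}=\Omega_{\psi_k}\cup B_1\cup\dots\cup B_k .$$
This gives $(X_{k+1},K_{k+1},\psi_{k+1})$. For $g$ supported in $K_k$, write $U_kg=g\circ\psi_k$, extended by zero. The map $U_k$ is an $L^1$ isometry. After step $k$, property (1) allows us to choose:

- a compact set $\Lambda_k$ of points whose $X_{k+1}$-orbits stay in $\operatorname{int}K_{k+1}$ for $|t|\le k$, such that $\psi_{k+1}(\omega)\in\Lambda_k$ for all $\omega\in B^{(k)}$ outside a set of measure $2\varepsilon_k$;
- a number $\delta_k>0$ such that every entire Beltrami field which is $\delta_k$-close to $X_{k+1}$ in $C^1(K_{k+1})$ is gradient-like on $K_k$, and its orbits starting within $\delta_k$ of $\Lambda_k$ exist for $|t|\le k$;
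- for $j\le k$, continuous functions $g_{kj}$ supported in $K_{k+1}$ with $\|U_{k+1}g_{kj}-1_{B_j}\|_{L^1}<2\varepsilon_k$.

We take $\varepsilon_l\le2^{-l}\min(1,\delta_1,\dots,\delta_{l-1})$. We also take it so small that
$$\|U_{l+1}g-U_lg\|_{L^1}\le2^{-l} \tag{6.1}$$
for all $g_{kj}$ with $k<l$, and for those of the first $l$ elements of $\mathcal D$ which are supported in $K_l$. This is possible. By property (2) and uniform continuity, the two functions are close in $L^1(\Omega_{\psi_l})$. Since they have the same norm, $U_{l+1}g$ is small in $L^1$ outside that set.

The fields $X_k$ converge to a field $X\in\mathscr G$, which can be made as close to $X_1$ on $K_1$ as we wish. By the Borel–Cantelli lemma, for almost every $\omega$ and all large $k$, the point $\psi_k(\omega)$ is defined and
$$|\psi_{k+1}(\omega)-\psi_k(\omega)|<\varepsilon_k,\qquad\psi_{k+1}(\omega)\in\Lambda_k .$$
So $\psi_k$ converges almost everywhere to a map $\psi$. Moreover, $\psi(\omega)$ is within $\delta_k$ of $\Lambda_k$ for all large $k$, so its $X$-orbit exists for all times.

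By (6.1), $U_kg\to g\circ\psi$ in $L^1$ for $g\in\mathcal D$. Hence $\psi_*m=\mathrm{Leb}$. By (6.1) again, $g_{kj}\circ\psi\to1_{B_j}$ in $L^1$ as $k\to\infty$. So $\psi$ generates the $\sigma$-algebra of $\Omega$ modulo null sets. As the spaces are standard, $\psi$ is an isomorphism modulo null sets. In particular, almost every orbit of $X$ is complete.

Finally, fix $\omega$ as above and any $t\in\mathbb R$. For large $k$, the $X_k$-orbit of $\psi_k(\omega)$ stays in $\operatorname{int}K_k$ up to time $t$. It therefore remains on one crossing, and
$$\psi_k(T^t\omega)=\phi_{X_k}^t(\psi_k(\omega))\longrightarrow\phi_X^t(\psi(\omega)).$$
Thus $X$ realizes $(T^t)$. This proves Theorem A, together with the density of the realizations in $\mathscr G$. ∎

## Appendices

### A. Proof of Lemma 5.2: the first direction field

Start with a function $f$ showing that $X$ is gradient-like near $L_0\cup\Sigma$. We modify it only near $\Sigma$, keeping $X\cdot\nabla f>0$ there. By Lemma 4.4(1), it remains to obtain (C). Let $V$ be the tangential part of $X$, let $W=\nabla_\Sigma f$, and let $J$ be the rotation by $\pi/2$ in $T\Sigma$. Near $\Gamma$ we have $V\cdot W>0$.

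*Step 1: near the tangency curves.* The direction $JW$ satisfies (C), since $b=0$ for it. To extend it over the disk, we must correct its winding number on each component of $\Gamma$.

At a point $x_0\in\Gamma$, we can replace $\nabla f(x_0)$ by any vector $\xi$ with $\xi\cdot X(x_0)>0$. To do so, add
$$\chi(x)\,(\xi-\nabla f(x_0))\cdot(x-x_0)$$
to $f$, where $\chi$ is a logarithmic cutoff with small support and with $|x-x_0||\nabla\chi|$ small. This preserves $X\cdot\nabla f>0$. We can thus arrange that $V\cdot JW$ changes sign as often as we wish on each component.

Travel along a component. In an arc where $V\cdot JW>0$, interpolate linearly from $JW$ to $V$. In a later arc where $V\cdot JW<0$, interpolate from $V$ to $-JW$. Throughout this operation $a>0$ and $b\ge0$, so (C) holds, and the direction makes a half-turn relative to $W$.

Using $-V$ instead, with the two signs exchanged, gives the opposite half-turn. The same operations are available starting from $-JW$. We can therefore make the winding number zero on every component, relative to a trivialization of $T\Sigma$ over $\Sigma\setminus\{p\}$.

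The angle function is then single-valued near $\Gamma$, and it extends smoothly. We obtain a unit field $e$ on $\Sigma\setminus\{p\}$ which satisfies (C) near the closure of a neighborhood $U$ of $\Gamma$. Fix a smaller neighborhood $U_0\Subset U$ and a disk $D^+$ slightly larger than $D$.

*Step 2: away from the tangency curves.* Every smooth change $g$ of $f|_\Sigma$ which vanishes on $U_0$ and is small in $C^0$ extends to a change of $f$ preserving $X\cdot\nabla f>0$. Indeed, $X$ is transverse to $\Sigma$ outside $U_0$. In a fixed flow collar $(y,t)\mapsto\phi^t_X(y)$, the function $g(y)\chi(t)$ has derivative $g(y)\chi'(t)$ along $X$. So we may work on $\Sigma$ alone.

By Lemma 4.5, there are functions $(\theta,s)$ near $D^+$ which are local coordinates, with $\partial_s$ a positive multiple of $e$. Cover $D^+\setminus U$ by coordinate rectangles $B_i$ of size $\varepsilon$, disjoint from $\overline{U_0}$, with multiplicity bounded independently of $\varepsilon$. Take functions $\chi_i\ge0$ supported in $\operatorname{int}B_i$, with $\sum\chi_i\le1$ everywhere and $\sum\chi_i=1$ near $D^+\setminus U$.

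In each $B_i$, choose a thin strip $R_i$ around a level of $s$. Using distinct levels, we make these strips disjoint. Compose $f$ with a smooth map, uniformly close to the identity, which preserves each $e$-orbit, is nondecreasing on it, and collapses its intersections with each strip to points. If the strips are thin enough, (C) still holds near $\overline U$. Now $\partial_sf=0$ on every $R_i$, and the variation of $f$ along each orbit in $B_i$ is $O(\varepsilon)$.

Choose smooth functions $g_i^\pm\ge0$, supported in disjoint closed rectangles $R_i^\pm\subset\operatorname{int}R_i$, such that along each orbit in $B_i$
$$\int(g_i^+-g_i^-)\,ds=\int\chi_i\,\partial_sf\,ds,\qquad\int g_i^\pm\,ds=O(\varepsilon).$$
The primitive in $s$ of $g_i^+-g_i^--\chi_i\partial_sf$ is supported in $B_i$ and is $O(\varepsilon)$. Adding these primitives to $f$ gives a function $f_1$ with
$$\partial_sf_1=\Big(1-\sum\chi_i\Big)\partial_sf+\sum(g_i^+-g_i^-).$$
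On $D^+$, the first term is supported in $U$, where it satisfies (C). It vanishes on the strips.

It remains to treat the rectangles $R_i^\pm$. The field $V$ does not vanish identically on $R_i$: otherwise Stokes' theorem would give $X\cdot n=\operatorname{curl}X\cdot n=0$ there. Hence there is a diffeomorphism $\Psi$, supported in the interiors of the strips, which maps $R_i^\pm$ into small disks and satisfies $\pm V\cdot\Psi_*e>0$ on $\Psi(R_i^\pm)$.

Let $e_0$ be the normalization of $\Psi_*e$. The pair $(f_1\circ\Psi^{-1},e_0)$ satisfies (C) near $D$. The total change of $f|_\Sigma$ in Step 2 is $O(\varepsilon)$ and vanishes on $U_0$, so it extends off $\Sigma$ as explained above. ∎

### B. Proof of Lemma 5.3: exponential Beltrami waves

*Case I.* Put $A=\chi/\kappa$, where $\chi$ is a cutoff equal to one near $D$ and supported where $\Phi$ is defined. Let
$$V=\operatorname{Re}\big(N^{-2}\kappa^{-1}Ae^{N\Phi}\big)\,n .$$
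Since $n\cdot\nabla\Phi=\kappa$, the field $\mathcal BV$ equals $\nabla\operatorname{Re}G$ up to an error of the required size.

Let $g$ be $(\Delta+1)V$, cut off between $Nz=M+2$ and $Nz=M+3$. As $\nabla\Phi\cdot\nabla\Phi=O(z)$, we have
$$|\nabla^jg|\le C_jN^{j-1}e^{-cN|z|}.$$
By (3.1), the field $Y=\mathcal B(V-\mathcal Kg)$ is Beltrami on $\{Nz<M+2\}$.

To estimate $\nabla^j\mathcal Kg$, split the kernel smoothly at distance $1/N$. In the near part, put the derivatives on $g$. This gives $O(N^{j-3})$.

In the far part, put them on the kernel. The measure $e^{-cN|z|}dx$ gives mass at most $Cr^2/N$ to a ball of radius $r$. Summing over dyadic shells gives $O(N^{j-3})$ for $j=2,3$, and $O(1/N)$ for $j=0,1$.

Hence $|\mathcal B\mathcal Kg|\le C/N$ and $|\nabla\mathcal B\mathcal Kg|\le C$. On compact subsets of $\{z<0\}$, the Beltrami fields $Y$ tend to zero uniformly, and therefore in $C^\infty$.

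*Case II.* Put $x^*=x/|x|^2$. The function $u(x)=|x|^{-1}w(x^*)$ solves $\Delta u+u=0$ exactly when $\Delta w+|x^*|^{-4}w=0$. This potential is smooth near the closure of the image of $\mathcal U$, and we extend it with compact support. Theorem 3.2 with $\xi=N(n_0+in_1)$ gives, after normalization, a solution
$$u=N^{-2}|x|^{-1}e^{N\Phi}(1+r),\qquad\|r\|_{C^3(\mathcal U)}=O(1/N).$$

The field $\nabla u\times x$ is divergence-free and solves the Helmholtz equation. Therefore
$$Y=\operatorname{Re}\mathcal B(\nabla u\times x)=\operatorname{Re}\big(\nabla(u+x\cdot\nabla u)+ux+\nabla u\times x\big)$$
is a Beltrami field. Since $x\cdot\nabla\Phi=-(\Phi+1/(2\rho))$, it has the stated form with
$$A=-\frac{\Phi+1/(2\rho)}{|x|}.$$
This amplitude does not vanish where $\operatorname{Re}\Phi\ge0$. Outside $\overline O$ we have $\operatorname{Re}\Phi<0$, which gives the convergence to zero. ∎
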